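\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}

\title[Weighted Bergman kernels and the Treves conjecture]{Weighted Bergman kernels and the Treves conjecture in several complex variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Treves' symplectic criterion for analytic hypoellipticity fails for the Szeg\H{o} kernel, the Bergman kernel and the $\dbar$-Neumann problem. We give an explicit polynomial weight on $\C^2$, strictly plurisubharmonic off the origin, whose model hypersurface has a Szeg\H{o} kernel with analytic singularities off the diagonal. In every dimension at least three we obtain bounded real-analytic domains, strictly pseudoconvex except along one transverse circle, on which the $\dbar$-Neumann problem is not analytic hypoelliptic. Any prescribed Gevrey class can fail as well.

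In the opposite direction, for positive combinations of squared monomials of finite type we prove that $K_{\tau\varphi}$ decays off the diagonal at the rate $e^{-c\tau}$, and that the Szeg\H{o} and Bergman kernels are analytic off the diagonal.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem and previous results}
Let $\varphi$ be a plurisubharmonic polynomial on $\C^n$, and let $K_\varphi$ be the reproducing kernel of the entire functions that are square integrable against $e^{-2\varphi}$. Off-diagonal bounds for such kernels were proved by Christ \cite{christ} for $n=1$, and by Delin \cite{delin} and Dall'Ara \cite{dallara} in several variables. One of the main reasons for seeking them is that the Szeg\H{o} kernel of
\[
\Omega_\varphi:=\{(z,w)\in\C^n\times\C:\ \Im w>\varphi(z)\},\qquad M_\varphi:=\partial\Omega_\varphi,
\]
is a superposition of weighted kernels (see \cite{haslinger}):
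\begin{equation}\label{szego}
S\big((z,w),(z',w')\big)=\frac1{2\pi}\int_0^\infty K_{\tau\varphi}(z,z')\,e^{i\tau(w-\overline{w'})}\,d\tau .
\end{equation}
Thus the behavior of $K_{\tau\varphi}$ for large $\tau$ determines the regularity of $S$. The bounds just mentioned gain at most a factor $e^{-c\sqrt\tau}$ off the diagonal, which corresponds to a Gevrey class. We ask when $S$ is real-analytic there. This is the kernel form of the problem of analytic hypoellipticity in complex analysis.

At strictly pseudoconvex points, analytic hypoellipticity is a theorem of Treves \cite{treves78} and Tartakoff \cite{tartakoff}. Christ and Geller \cite{christ-geller} showed that it fails for $\varphi(z)=(\Re z)^{4}$ on $\C$. Their hypersurface contains \emph{Treves curves}, that is, non-constant real curves tangent to the kernel of the Levi form.

Treves \cite{treves99} conjectured that analytic hypoellipticity holds exactly when all strata of the Poisson stratification of the characteristic variety are symplectic (see also \cite{bove-treves}). He stated this for sums of squares of vector fields. Applied to the real and imaginary parts of the CR vector fields, the criterion gives a prediction for the Szeg\H{o} and Bergman kernels and the $\dbar$-Neumann problem, where the question originated. We call this prediction the CR form of the conjecture. It agrees with the regularity theorems of Derridj and Tartakoff \cite{derridj-tartakoff} and Grigis and Sj\"ostrand \cite{grigis-sjostrand}, and with the irregularity theorems of Christ \cite{christ94} and Francsics and Hanges \cite{francsics-hanges}.

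For general sums of squares, the sufficiency of the criterion was disproved by Albano, Bove and Mughetti \cite{abm} (see also \cite{bove-mughetti}). Their operators do not come from CR structures, and we know of no earlier counterexample to the CR form.

\subsection{Our results}
Consider the weight on $\C^2$
\begin{equation}\label{example}
\varphi(z)=|z_2|^2+\tfrac19|z_1|^6-\tfrac12|z_1|^4|z_2|^2+|z_1|^2|z_2|^4+|z_1|^2|z_2|^8+A|z|^{14},
\end{equation}
where $A$ is a large constant. We prove (Theorem \ref{main-thm}) that $\varphi$ is strictly plurisubharmonic off the origin, and that \emph{the Szeg\H{o} and Bergman kernels of $\Omega_\varphi$ fail to be analytic at every pair of distinct points of the line $\{z=0\}\cap M_\varphi$.}

This contradicts the CR form of the conjecture. Indeed, put $t=\Re w$ and let $\vartheta$ be the real $1$-form on $M_\varphi$ that annihilates the complex tangent spaces and satisfies $\vartheta(\partial_t)=1$. The characteristic variety is $\{\tau\vartheta:\tau\ne0\}$, and the symplectic form restricts to $d\tau\wedge\vartheta+\tau\,d\vartheta$. Since the Levi form never vanishes identically, the strata are the components of $\{z\neq0\}$ and $\{z=0\}$. The former are symplectic by strict pseudoconvexity, and on the latter the form is $d\tau\wedge dt$. There are no Treves curves. Nor can the criterion be repaired by subdividing the weakly pseudoconvex set according to type, multitype or any other local invariant, because this set is one orbit of the automorphisms $t\mapsto t+t_0$.

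The failure can be made much worse. For every $n\geq2$ and $\sigma<\infty$ there are such weights on $\C^n$ for which the kernels are not of Gevrey class $\sigma$. They can be chosen to agree with $|z_1|^{4k+2}+|z_2|^2+\dots+|z_n|^2$ to any prescribed order at the origin, with $k$ depending only on $\sigma$. We also obtain bounded real-analytic Reinhardt domains in $\C^{n+1}$, strictly pseudoconvex off a single transverse circle, on which the $\dbar$-Neumann problem is not hypoelliptic in the given class (Theorem \ref{neumann-thm}).

The minus sign in \eqref{example} is essential. Suppose that
\begin{equation}\label{monomial}
\varphi(z)=\sum_{\gamma\in\Gamma}A_\gamma|z^\gamma|^2,\qquad A_\gamma>0,
\end{equation}
where $\Gamma\subset\N^n\setminus\{0\}$ is finite and contains a multiple of each coordinate vector. These are the monomial weights proposed in \cite{dallara} and studied for $n=2$ in \cite{dallara2}. We prove (Theorem \ref{monomial-thm}) that
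\[
|K_{\tau\varphi}(z,z')|\leq Ce^{\tau\varphi(z)+\tau\varphi(z')}e^{-c\tau}\qquad(\tau\geq1)
\]
locally uniformly for $z\neq z'$, and that the Szeg\H{o} and Bergman kernels are analytic at all pairs of distinct boundary points. No comparability of the eigenvalues of the complex Hessian is assumed. Reversing the one negative sign in \eqref{example} therefore restores analyticity, while leaving the stratification unchanged.

\subsection{Structure of the paper and methods}
All our weights are invariant under the torus, so the kernels are determined by the moments $c_\alpha(\lambda)=\int|z^\alpha|^2e^{-\lambda\varphi}$. Section \ref{prel} recalls the formulas. In Section \ref{zero-sec} we show that regularity at a single pair of points forces all the moments to be zero-free in a common complex region. The role of such zeros was discovered in \cite{christ-geller}. Our argument is close in spirit to the one Christ used for translation-invariant weights in \cite{christ-zelditch}.

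In Section \ref{obs-sec} we use the zero-free region to bound a variance, as one does in Lee--Yang theory \cite{yang-lee}, and deduce an inequality for the weight itself. Section \ref{constr-sec} constructs weights that violate it, and Section \ref{main-sec} contains the main theorems. Section \ref{monomial-sec} treats the weights \eqref{monomial}.

The geometry behind \eqref{example} is as follows. The determinant of the complex Hessian is comparable to $(|z_1|^2-|z_2|^2)^2+|z|^{12}$ near the origin. Over the small tori $|z_1|=|z_2|$ there are helices that are almost Treves curves, and they drift along the line $\{z=0\}$. Spiraling around a transverse curve was used by Christ \cite{christ-spiral} to destroy $C^\infty$ hypoellipticity for smooth CR structures of infinite type. With a second variable to set the scale, spiraling becomes compatible with polynomial data and finite type.

\subsection{Further directions}
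Our construction needs $n\geq2$, and it says nothing about hypersurfaces in $\C^2$. We do not determine the optimal Gevrey class of the examples, and we do not treat their sub-Laplacians. It would also be interesting to find a geometric equivalent of the criterion in Theorem \ref{zero-thm}.

\section{Preliminaries}\label{prel}

The letters $C$ and $c$ denote positive constants that may change from line to line. They never depend on the multi-index $\alpha$ or on the parameters $\lambda,\Lambda,\tau$. For real vectors, $|\cdot|$ is the $\ell^1$ norm. Integrals over subsets of $\C^n$ are taken with respect to Lebesgue measure, and $H_\varphi=(\varphi_{j\bar k})$ is the complex Hessian.

\subsection{Reinhardt weights and their moments}

\begin{dfn}
A \emph{Reinhardt weight} is a proper, real-analytic, plurisubharmonic function $\varphi:X\to[0,\infty)$ that vanishes exactly at the origin and depends only on $u_j:=|z_j|^2$, $1\leq j\leq n$. We require that either $X=\C^n$ and $\varphi$ is a polynomial, or $X$ is a complete Reinhardt domain contained in the unit ball.
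\end{dfn}

We put $x_j:=\log u_j$ and write $\varphi(z)=\phi(x)$, with $\phi=+\infty$ outside the logarithmic image of $X$. Subscripts on $\phi$ denote derivatives in $x$. The function $\phi$ is convex and non-decreasing in each variable, and $\phi_{jk}=z_j\bar z_k\varphi_{j\bar k}$. Moreover,
\begin{equation}\label{growth}
0\leq\phi_j\leq Cu_j\ \text{ near }z=0,\qquad \varphi\geq cu_j\ \text{ whenever }u_j\geq1.
\end{equation}
The last bound follows by monotonicity from its restriction to the $z_j$-axis.

The \emph{moments} of $\varphi$ are the holomorphic functions
\[
c_\alpha(\lambda):=\int_X|z^\alpha|^2e^{-\lambda\varphi}=\pi^n\int_{\R^n}e^{(\alpha+\mathbf 1)\cdot x-\lambda\phi(x)}\,dx\qquad(\alpha\in\N^n,\ \Re\lambda>0),
\]
where $\mathbf 1=(1,\dots,1)$. By \eqref{growth}, $|z^\alpha|^2\leq e^{C|\alpha|\varphi}$. Hence, if $\Lambda_\alpha:=C(1+|\alpha|)$ with $C$ large,
\begin{equation}\label{upper}
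\int_{\{\varphi\geq y\}}|z^\alpha|^2e^{-\lambda\varphi}\leq Ce^{-(\lambda-\Lambda_\alpha)y}\qquad(\lambda\geq\Lambda_\alpha,\ y\geq0).
\end{equation}
Integrating over a small ball in $\{\varphi<\eps\}$ that stays away from the coordinate hyperplanes, we also get
\begin{equation}\label{lower}
c_\alpha(\lambda)\geq C_\eps^{-1-|\alpha|}e^{-\eps\lambda}\qquad(\lambda>0,\ \eps>0).
\end{equation}

\subsection{Szeg\H{o} and Bergman kernels}
Put $\zeta_j:=z_j\overline{z_j'}$. Since the monomials form an orthogonal basis,
\[
K_{\tau\varphi}(z,z')=\sum_\alpha\frac{\zeta^\alpha}{c_\alpha(2\tau)}.
\]
Given a measure $\varpi$ on $(0,\infty)$, we define for $\Re s>0$
\begin{equation}\label{F-def}
F_\alpha(s):=\int\frac{e^{-\lambda s}}{c_\alpha(\lambda)}\,d\varpi(\lambda),\qquad R(s):=\int e^{-\lambda s}\,d\varpi(\lambda),
\end{equation}
and we set $F(\zeta,s):=\sum_\alpha\zeta^\alpha F_\alpha(s)$. We treat three kernels together.
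\begin{itemize}
\item[(S)] If $X=\C^n$, the Szeg\H{o} kernel \eqref{szego} of $\Omega_\varphi$, taken with respect to Lebesgue measure in $(z,\Re w)$, is $F/4\pi$. Here $s=(w-\overline{w'})/2i$, $d\varpi=d\lambda$ and $R(s)=1/s$.
\item[(B)] If $X=\C^n$, the Bergman kernel of $\Omega_\varphi$ is $F/4\pi$, with the same $s$, $d\varpi=\lambda\,d\lambda$ and $R(s)=1/s^2$ (see again \cite{haslinger}).
\item[(H)] If $X$ is bounded, let $D_\varphi:=\{(z,w)\in X\times\C:|w|^2<e^{-\varphi(z)}\}$. The monomial $z^\alpha w^{m-1}$ has squared norm $\pi c_\alpha(m)/m$. So the Bergman kernel of $D_\varphi$ is $e^sF/\pi$, where $e^{-s}=w\overline{w'}$, $\varpi=\sum_{m\geq1}m\delta_m$ and $R(s)=(2\sinh(s/2))^{-2}$.
\end{itemize}
In each case, \eqref{lower} and Fubini's theorem give
\begin{gather}
|F_\alpha(s)|\leq C_\eps^{1+|\alpha|}\qquad(\Re s\geq\eps),\label{interior}\\
\int_XF_\alpha(s+\varphi(z))\,|z^\alpha|^2=R(s)\qquad(\Re s>0).\label{identity}
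\end{gather}

\subsection{Regularity on the axis}
Let $\Omega$ be $\Omega_\varphi$ or $D_\varphi$. We call $\partial\Omega\cap\{z=0\}$ the \emph{axis}. It is a line or a circle, transverse to the complex tangent spaces.

\begin{dfn}\label{reg-dfn}
Let $\sigma\geq1$. A kernel $\mathcal K$ as in \emph{(S)}, \emph{(B)} or \emph{(H)} is \emph{$\sigma$-regular} at $(p,q)\in\partial\Omega\times\partial\Omega$ if
\[
|\partial_Z^\beta\mathcal K(Z,Z')|\leq C^{|\beta|+1}\,\beta!^{\,\sigma}\dist(Z',\partial\Omega)^{-C}
\]
for all multi-indices $\beta$, all $Z\in\Omega$ near $p$ and all $Z'\in\Omega$ near $q$.
\end{dfn}

A kernel of Gevrey class $\sigma$ up to the boundary near $(p,q)$ is $\sigma$-regular there. In particular, a kernel that continues analytically across $(p,q)$ is $1$-regular.

\section{Zero-free regions for the moments}\label{zero-sec}

\begin{thm}\label{zero-thm}
Let $\varphi$ be a Reinhardt weight. Suppose that one of the kernels \emph{(S)}, \emph{(B)}, \emph{(H)} is $\sigma$-regular at some pair of distinct points of the axis. Then there are $C_*,c_*>0$ such that, for all $\alpha\in\N^n$,
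\begin{equation}\label{zerofree}
c_\alpha(\lambda)\neq0\qquad\text{if }\ \Re\lambda\geq C_*(1+|\alpha|)\ \text{ and }\ |\Im\lambda|\leq c_*(\Re\lambda)^{1/\sigma}.
\end{equation}
Conversely, if $X=\C^n$ and \eqref{zerofree} holds with $\sigma=1$, then the kernels \emph{(S)} and \emph{(B)} continue analytically across every pair of distinct points of the axis.
\end{thm}

\begin{proof}
Let $\lambda$ be as in \eqref{zerofree}, and put $\Lambda:=\Re\lambda$ and $h:=1/\Lambda$. We shall take $c_*$ small and then $C_*$ large. The plan is to build an approximate reciprocal of $c_\alpha(\lambda)$ from a truncated inverse Laplace transform of $F_\alpha$.

\emph{Step 1: the hypothesis in terms of $F_\alpha$.}
Take $|z_j|=|z_j'|$ for all $j$, and $y>\varphi(z)$. Choose $w,w'$ with $\Im w=\Im w'=y$ in cases (S) and (B), and with $|w|^2=|w'|^2=e^{-y}$ in case (H). Then $\Re s=y$. For small $y$ both points are close to the axis, and their distance from the boundary is at least $c(y-\varphi(z))$. Moving $w$ parallel to the axis changes only $\Im s$, and $|z^\alpha|^2F_\alpha(s)$ is a Fourier coefficient of $F$ in the arguments of $z$. Also, $F_\alpha(\bar s)=\overline{F_\alpha(s)}$. So there are $t_0,b>0$ such that
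\begin{equation}\label{hyp}
|z^\alpha|^2\,|\partial_t^jF_\alpha(y+it)|\leq C^{j+1}j!^{\,\sigma}(y-\varphi(z))^{-C}
\end{equation}
for $\varphi(z)<y\leq2b$ and $t\in T:=\{t_0\leq|t|\leq t_0+b\}$. In case (H) we may assume $t_0+b<2\pi$. In all cases, $0$ is then the only pole of $R$ with $|\Im s|\leq t_0+b$.

\emph{Step 2: a cutoff.}
Given $C_0$, we claim that for large $\Lambda$ there is an even function $\chi$ with values in $[0,1]$, equal to $1$ for $|t|\leq t_0$ and to $0$ for $|t|\geq t_0+b$, with the following property. If $\nu\in\{1,\sigma\}$ and $|f^{(j)}|\leq C_0^j\,j!^{\,\nu}$ on $T$ for all $j$, then
\begin{equation}\label{cutoff}
\Big|\int\chi'(t)f(t)e^{i\lambda t}\,dt\Big|\leq e^{-c\Lambda^{1/\nu}}.
\end{equation}
Put $J_\nu:=\lfloor\eps\Lambda^{1/\nu}\rfloor$. Let $\kappa_J$ be the convolution of $J+1$ copies of the uniform probability density on $[0,b/(2J+2)]$, and set $\chi'(t):=-(\kappa_{J_1}*\kappa_{J_\sigma})(t-t_0)$ for $t>0$. For both values of $\nu$ we have $\|\chi^{(j+1)}\|_{L^1}\leq2(CJ_\nu)^j$ when $j\leq J_\nu$. After $J_\nu$ integrations by parts, the left side of \eqref{cutoff} is at most
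\[
2e^{(t_0+b)|\Im\lambda|}\big((CJ_\nu+C_0J_\nu^{\,\nu})/\Lambda\big)^{J_\nu}.
\]
Choosing first $\eps$ and then $c_*$ small proves the claim. We take $C_0$ large enough for the two applications below.

We shall also use that, for holomorphic $g$,
\begin{equation}\label{shift}
\frac{d}{dy}\int\chi(t)g(y+it)\,dt=i\int\chi'(t)g(y+it)\,dt.
\end{equation}
If $g$ has a pole at $0$, this holds for $y\neq0$, and the integral on the left jumps by $2\pi$ times the residue as $y$ increases through $0$.

\emph{Step 3: localization of \eqref{identity}.}
Write $R=R_0+R_1$, where $R_0$ and $R_1$ are the contributions of $\{\varphi<b\}$ and $\{\varphi\geq b\}$ to \eqref{identity}. For all $\mu>0$,
\[
\frac1{c_\alpha(\mu)}\int_{\{\varphi\geq b\}}|z^\alpha|^2e^{-\mu\varphi}\leq C^{1+|\alpha|}e^{-\mu b/2}.
\]
For $\mu\geq\Lambda_\alpha$ this follows from \eqref{upper} and \eqref{lower}. For smaller $\mu$ it holds because the left side is at most $1$. By \eqref{F-def}, $R_1$ is therefore holomorphic and bounded by $C^{1+|\alpha|}$ on $\{\Re s>-b/4\}$.

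Apply \eqref{shift} to $g(s)=(R-R_1)(s)e^{\lambda s}$ between $y=-b/8$ and $y=h$. Cauchy's estimates allow us to use \eqref{cutoff} with $\nu=1$, and we get
\begin{equation}\label{residue}
\int\chi(t)R_0(h+it)e^{\lambda(h+it)}\,dt=2\pi\varrho+O\big(C^{1+|\alpha|}e^{-c\Lambda}\big).
\end{equation}
The residue $\varrho$ is $1$ in case (S) and $\lambda$ in the other cases. By the definition of $R_0$, the left side of \eqref{residue} equals
\begin{equation}\label{average}
\int_{\{\varphi<b\}}I(\varphi(z))\,|z^\alpha|^2e^{-\lambda\varphi(z)},
\end{equation}
where
\[
I(y):=\int\chi(t)F_\alpha(y+h+it)e^{\lambda(y+h+it)}\,dt .
\]

\emph{Step 4: $I$ is almost constant.}
Let $m(y):=\max_{\{\varphi\leq y\}}|z^\alpha|^2$. This function is log-concave because $\phi$ is convex. By \eqref{hyp}, \eqref{shift} and \eqref{cutoff} with $\nu=\sigma$,
\[
|I'(y)|\leq\eta\,\frac{e^{\Lambda y}}{m(y)}\quad(0<y\leq b),\qquad\eta:=C\Lambda^Ce^{-c\Lambda^{1/\sigma}}.
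\]
Let $y_0$ maximize $m(y)e^{-\Lambda y}$ on $[0,b]$. By log-concavity, $e^{\Lambda y}/m(y)$ does not decrease as $y$ moves away from $y_0$. Hence
\begin{equation}\label{const}
|I(y)-I(y_0)|\leq b\eta\,\frac{e^{\Lambda y}}{m(y)}\qquad(0<y\leq b).
\end{equation}
Since $|z^\alpha|^2\leq m(\varphi(z))$, replacing $I(\varphi(z))$ by $I(y_0)$ changes \eqref{average} by $O(\eta)$.

Next, $m(b/4)\geq C^{-|\alpha|}$. So \eqref{interior} and \eqref{const}, both used at $y=b/4$, give $|I(y_0)|\leq C^{1+|\alpha|}e^{\Lambda b/2}$. By \eqref{upper}, the contribution of $\{\varphi\geq b\}$ to $c_\alpha(\lambda)$ is at most $C^{1+|\alpha|}e^{-\Lambda b}$ in modulus. Altogether,
\[
I(y_0)\,c_\alpha(\lambda)=2\pi\varrho+O(\eta)+O\big(C^{1+|\alpha|}e^{-c\Lambda}\big).
\]
The right side is not zero if $C_*$ is large. This proves \eqref{zerofree}.

\emph{Step 5: the converse.}
We may assume that $c_*\leq1$ and, by \eqref{upper}, that $|c_\alpha|\leq C$ in the region \eqref{zerofree}. Put $\Lambda_*:=2C_*(1+|\alpha|)$. For $\Lambda\geq\Lambda_*$, apply Harnack's inequality to $\log(C/|c_\alpha|)$ on the disc with center $\Lambda$ and radius $c_*\Lambda/2$. Together with \eqref{lower}, it gives
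\[
|c_\alpha(\lambda)|^{-1}\leq C_\eps^{1+|\alpha|}e^{3\eps\Lambda}\qquad(\Re\lambda=\Lambda,\ |\Im\lambda|\leq c_*\Lambda/4).
\]
Given $t>0$, deform the path in \eqref{F-def} to $\lambda=\Lambda-\frac{ic_*}4(\Lambda-\Lambda_*)_+$, and take $\eps$ small compared with $c_*t$. This continues every $F_\alpha$ to one fixed neighborhood of $it$, with $|F_\alpha|\leq C^{1+|\alpha|}$. Hence $F$ is holomorphic near $(0,it)$. The case $t<0$ follows by conjugation.
\end{proof}

\section{A geometric obstruction to regularity}\label{obs-sec}

We measure the strict convexity of $\phi$ by
\[
\Theta(x',x):=\phi(x')-\phi(x)-\nabla\phi(x)\cdot(x'-x)\geq0 .
\]

\begin{thm}\label{obs-thm}
Let $\varphi$ be a Reinhardt weight satisfying \eqref{zerofree}. Then there is $C$ such that
\begin{equation}\label{obstruction}
|\phi(x')-\phi(x)|\leq C\,(|x|+|x'|)\,\Theta(x',x)^{1/(2\sigma)}\qquad\forall x,x'\in(-\infty,-C]^n.
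\end{equation}
\end{thm}

Thus $\phi$ must be nearly constant in any direction in which it is nearly affine. The proof uses an elementary fact about log-concave measures.

\begin{lem}\label{convex-lem}
Let $U:\R^n\to(-\infty,+\infty]$ be convex, finite on an open set, and with compact sublevel sets. Let $f(x)=U(x)+a\cdot x$, and let $\Var f$ be its variance for the probability measure proportional to $e^{-U}dx$. If $L\geq1$ and $U(x),U(x')\leq\min U+L$, then
\[
|f(x')-f(x)|\leq C_nL\big(1+\sqrt{\Var f}\,\big).
\]
\end{lem}

\begin{proof}
We may assume $\min U=U(0)=0$. Let $E:=\{U\leq1\}$. By convexity, $\{U\leq L\}\subseteq LE$ for every $L\geq1$, and so $\int e^{-U}\leq C_n\operatorname{vol}(E)$.

Let $a\cdot x$ attain its extreme values on $E$ at $x_\pm$, and let $W$ be their difference. Each of the sets $\frac34x_\pm+\frac14E\subseteq E$ has probability at least $c_n$. The values of $f$ on one set differ from those on the other by at least $W/2-1$. Hence $W\leq C_n(1+\sqrt{\Var f})$. Finally, $x,x'\in LE$, so $|f(x')-f(x)|\leq L+LW$.
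\end{proof}

\begin{proof}[Proof of Theorem \ref{obs-thm}]
The left side of \eqref{obstruction} is bounded. So it suffices to show that
\begin{equation}\label{goal}
|\phi(x')-\phi(x)|\leq C(|x|+|x'|)\Lambda^{-1/(2\sigma)}
\end{equation}
whenever $\Lambda$ is large and $\Lambda\Theta(x',x)\leq1$. Put
\[
\alpha_j:=\lfloor\Lambda\phi_j(x)\rfloor,\qquad U(\xi):=\Lambda\phi(\xi)-(\alpha+\mathbf 1)\cdot\xi .
\]
By \eqref{growth}, $\nabla\phi(x)$ is as small as we wish. We may therefore assume that $\Lambda/2$ exceeds both $\Lambda_\alpha$ and $C_*(1+|\alpha|)$. We also assume $c_*\leq1$.

By \eqref{zerofree}, the function $g(\mu):=\log\big(c_\alpha(\Lambda+\mu)/c_\alpha(\Lambda)\big)$ is holomorphic for $|\mu|\leq\rho:=c_*\Lambda^{1/\sigma}/4$. Since $\log c_\alpha$ is convex and decreasing on the positive axis, \eqref{upper} and \eqref{lower} give
\[
\Re g\leq\log\frac{c_\alpha(\Lambda-\rho)}{c_\alpha(\Lambda)}\leq\frac{2\rho}{\Lambda}\log\frac{c_\alpha(\Lambda/2)}{c_\alpha(\Lambda)}\leq C\rho .
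\]
The variance of $\phi$ for the measure proportional to $e^{-U}$ is $g''(0)$. The Borel--Carath\'eodory inequality thus yields
\begin{equation}\label{variance}
\Var\phi\leq C/\rho\leq C\Lambda^{-1/\sigma}.
\end{equation}

It remains to place $x$ and $x'$ in a sublevel set of $U$. With $\beta:=\alpha+\mathbf 1-\Lambda\nabla\phi(x)\in(0,1]^n$, we have
\[
U(\xi)-U(x)=\Lambda\Theta(\xi,x)-\beta\cdot\xi+\beta\cdot x.
\]
We claim that $\Lambda\Theta(\xi,x)\geq\beta\cdot\xi$ for all $\xi$. This is clear if $\xi^*:=\max_j\xi_j\leq0$. Otherwise \eqref{growth} gives
\[
\Theta(\xi,x)\geq c(1+\xi^*)-|\nabla\phi(x)|\,\xi^*-\big(\phi(x)-x\cdot\nabla\phi(x)\big)\geq\tfrac c2(1+\xi^*),
\]
provided all the $x_j$ are sufficiently negative. The claim follows for large $\Lambda$.

Consequently $\min U\geq U(x)-|x|$, while $U(x')\leq U(x)+1+|x'|$. Apply Lemma \ref{convex-lem} with $f=\Lambda\phi$ and $L=1+|x|+|x'|$. Together with \eqref{variance}, it gives \eqref{goal}.
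\end{proof}

\section{Weights with an isolated degeneracy}\label{constr-sec}

\subsection{Prescribing the determinant}
We first work in $\C^2$, and put $r:=u_1+u_2$. For a function $\psi$ of $(u_1,u_2)$,
\[
\psi_{j\bar j}=\partial_{u_j}(u_j\partial_{u_j}\psi),\qquad|\psi_{1\bar2}|^2=u_1u_2(\partial_{u_1}\partial_{u_2}\psi)^2.
\]
Fix integers $k,\ell\geq1$, and put
\[
f:=(u_1-u_2^\ell)^{2k},\qquad d:=(2k+1)\ell.
\]
We call $\ell i+j$ the \emph{weighted degree} of $u_1^iu_2^j$. Let $\mathcal J$ be the linear map sending $u_1^iu_2^j$ to $u_1^{i+1}u_2^j/(i+1)^2$, so that $(\mathcal Jg)_{1\bar1}=g$. The polynomial $Q:=\mathcal Jf$ is homogeneous of weighted degree $d$, and
\begin{equation}\label{Q}
u_1\partial_{u_1}Q=\frac{(u_1-u_2^\ell)^{2k+1}+u_2^d}{2k+1}.
\end{equation}

\begin{prop}\label{constr-prop}
For every integer $N\geq d$ there is a polynomial Reinhardt weight $\varphi$ on $\C^2$ such that:
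\begin{enumerate}
\item[\emph{(i)}] $\varphi$ is strictly plurisubharmonic off the origin;
\item[\emph{(ii)}] $\varphi-u_2-Q$ contains only terms of weighted degree greater than $d$;
\item[\emph{(iii)}] $\det H_\varphi$ is comparable to $f+r^N$ near the origin;
\item[\emph{(iv)}] $\varphi=(2k+1)^{-2}u_1^{2k+1}+u_2+O(r^{\ell+1})$.
\end{enumerate}
For $k=\ell=1$ and $N=6$, one can take the weight \eqref{example} with any sufficiently large $A$.
\end{prop}

\begin{proof}
For a formal power series $\psi$ in $u$, the equation $\det H_{u_2+\psi}=f$ follows from
\begin{equation}\label{fixed}
\psi=\mathcal J\big(f-\psi_{1\bar1}\psi_{2\bar2}+|\psi_{1\bar2}|^2\big).
\end{equation}
The quadratic part of the right side sends terms of weighted degrees $e$ and $e'$ to terms of weighted degree $e+e'-1$. Since $d>1$, iteration starting from $Q$ converges formally to a solution $\psi$, and $\psi-Q$ has only terms of weighted degree greater than $d$. Every iterate agrees with $(2k+1)^{-2}u_1^{2k+1}$ modulo terms of ordinary degree greater than $\ell$, because \eqref{fixed} preserves this property.

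Let $\varphi_0$ be the Taylor polynomial of $u_2+\psi$ of degree $N+1$ in $u$. Then $\det H_{\varphi_0}=f+O(r^{N+1})$. In particular, near the origin,
\begin{equation}\label{det0}
\tfrac12f-Cr^N\leq\det H_{\varphi_0}\leq2f+Cr^N.
\end{equation}

For $k=\ell=1$ and $N=6$ we may instead take
\[
\varphi_0=u_2+Q+u_1u_2^4,\qquad Q=\tfrac19u_1^3-\tfrac12u_1^2u_2+u_1u_2^2 .
\]
The diagonal entries of $H_{\varphi_0}$ are then $(u_1-u_2)^2+u_2^4$ and $1+O(r^2)$. The squared modulus of the off-diagonal entry is
\[
u_1u_2(2u_2-u_1+4u_2^3)^2=u_2^4+O(r^3|u_1-u_2|)+O(r^6).
\]
The terms $u_2^4$ cancel in the determinant, and \eqref{det0} holds again.

In both cases put $\varphi:=\varphi_0+Ar^{N+1}$. Since $H_{\varphi_0}=\operatorname{diag}(0,1)+O(r)$,
\[
\det H_\varphi=\det H_{\varphi_0}+A\,(r^{N+1})_{1\bar1}+O_A(r^{N+1}).
\]
The complex Hessian of $r^{N+1}$ is comparable to $r^N$ times the identity. So there is $A_0$ such that (iii) holds for each $A\geq A_0$. For $A=A_0$, the weight is strictly plurisubharmonic on some set $\{0<r\leq r_0\}$, and it remains so there when $A$ increases. On $\{r\geq r_0\}$ we have $\|H_{\varphi_0}\|\leq Cr^N$, so (i) holds for large $A$.

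Properties (ii) and (iv) are inherited from $\varphi_0$, since $N\geq d$. Finally, $\varphi$ is non-decreasing in each $u_j$, and by (i) it is a non-constant polynomial on each coordinate axis. Hence it is proper and vanishes only at the origin.
\end{proof}

\subsection{A nearly affine direction}

\begin{prop}\label{drift-prop}
Let $\varphi$ be as in Proposition \ref{constr-prop}. Let $\widetilde\varphi$ be a Reinhardt weight in $n\geq2$ variables such that, near the origin,
\[
\widetilde\varphi(z)=\varphi(z_1,z_2)+|z_3|^2+\dots+|z_n|^2+O(|z|^{2N+4}).
\]
Then $\widetilde\varphi$ does not satisfy \eqref{obstruction} if
\begin{equation}\label{numerology}
\frac1{2\sigma}+\frac N{2k}\Big(\frac{k+1}\sigma-1\Big)>d .
\end{equation}
\end{prop}

\begin{proof}
We first compute without the error term. Let $\eps\to0^+$, and put $\delta:=\eps^{N/(2k)}$. Let $x$ be the point where $u_1=\eps^\ell$ and $u_2=\dots=u_n=\eps$. Starting from $x$, follow the flow
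\[
\dot x_1=1,\qquad\dot x_2=-\phi_{12}/\phi_{22},\qquad\dot x_j=0\quad(j\geq3)
\]
for time $\delta$, and call the endpoint $x'$. Since $\phi_{12}/\phi_{22}=O(u_1)$, each $u_j$ changes along the path only by a factor $1+O(\delta)$.

The derivative $\phi_2$ is constant along the path. By (iii),
\[
0\leq\dot\phi_1=\phi_{11}-\frac{\phi_{12}^2}{\phi_{22}}=\frac{u_1\det H_\varphi}{\varphi_{2\bar2}}\leq C\eps(\delta^{2k}+\eps^N)\leq C\eps\delta^{2k}.
\]
The time derivative of $\Theta(\cdot,x)$ is $\phi_1-\phi_1(x)$. Integrating twice, we get
\begin{equation}\label{flat}
\Theta(x',x)\leq C\eps\,\delta^{2k+2}.
\end{equation}

On the other hand, (ii) and \eqref{Q} show that, along the path,
\[
\phi_1=\frac{1+o(1)}{2k+1}\,\eps^d,\qquad\phi_{12}=\frac{d+o(1)}{2k+1}\,\eps^d,\qquad\frac{\phi_2}{\phi_{22}}=1+o(1).
\]
Thus $\dot\phi=\phi_1-\phi_2\phi_{12}/\phi_{22}=(1-d+o(1))\eps^d/(2k+1)$. Since $d\geq3$,
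\begin{equation}\label{drift}
|\phi(x')-\phi(x)|\geq c\,\eps^d\delta .
\end{equation}

The error term is a real-analytic function of $u$ vanishing to order $N+2$. Its first and second derivatives in $x$ are therefore $O(\eps^{N+2})$ on the segment from $x$ to $x'$. It changes the left sides of \eqref{flat} and \eqref{drift} by $O(\eps^{N+2}\delta^2)$ and $O(\eps^{N+2}\delta)$ respectively, so both inequalities hold for $\widetilde\varphi$.

Now \eqref{obstruction} would give
\[
\eps^d\delta\leq C\log(1/\eps)\,\eps^{1/(2\sigma)}\,\delta^{(k+1)/\sigma},
\]
which contradicts \eqref{numerology} as $\eps\to0$.
\end{proof}

\section{Failure of analytic and Gevrey regularity}\label{main-sec}

\begin{thm}\label{main-thm}
Let $n\geq2$, $k\geq1$ and $L\geq1$ be integers, and let $1\leq\sigma<k+1$. There is a polynomial Reinhardt weight
\[
\widetilde\varphi(z)=|z_1|^{4k+2}+|z_2|^2+\dots+|z_n|^2+O(|z|^L),
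\]
strictly plurisubharmonic on $\C^n\setminus\{0\}$, such that neither the Szeg\H{o} kernel nor the Bergman kernel of $\Omega_{\widetilde\varphi}$ is $\sigma$-regular at any pair of distinct points of the axis.

For $n=2$ and $\sigma=1$, the same conclusion holds for the weight \eqref{example} with $A$ large.
\end{thm}

\begin{proof}
Take $\ell\geq L$. Since $\sigma<k+1$, we can choose $N\geq d$ satisfying \eqref{numerology}. With $\varphi$ from Proposition \ref{constr-prop}, put
\[
\widetilde\varphi(z):=\varphi(z_1,z_2)+|z_3|^2+\dots+|z_n|^2+|z|^{2N+4}.
\]
This weight is strictly plurisubharmonic off the origin. If either kernel were $\sigma$-regular at one pair of distinct points of the axis, Theorems \ref{zero-thm} and \ref{obs-thm} would give \eqref{obstruction}, contradicting Proposition \ref{drift-prop}. The stated expansion follows from Proposition \ref{constr-prop}(iv) after rescaling $z_1$.

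For \eqref{example}, apply the same argument to $\widetilde\varphi=\varphi$ with $k=\ell=\sigma=1$, $d=3$ and $N=6$. Condition \eqref{numerology} then reads $\frac12+3>3$.
\end{proof}

\begin{thm}\label{neumann-thm}
Let $n\geq2$ and $1\leq\sigma<\infty$. There is a bounded pseudoconvex Reinhardt domain $D\subset\C^{n+1}$ with real-analytic boundary such that:
\begin{enumerate}
\item[\emph{(i)}] the weakly pseudoconvex boundary points form the circle $\{z=0,\ |w|=1\}$;
\item[\emph{(ii)}] the Bergman kernel is not $\sigma$-regular at any pair of distinct points $p,q$ of this circle;
\item[\emph{(iii)}] for any such $p,q$ there is a $\dbar$-closed form $g\in C^\infty_{(0,1)}(\overline D)$, supported in an arbitrarily small neighborhood of $q$, for which the canonical solution of $\dbar v=g$ is not of Gevrey class $\sigma$ up to the boundary in any neighborhood of $p$.
\end{enumerate}
In particular, the $\dbar$-Neumann problem on $(0,1)$-forms is neither analytic hypoelliptic nor Gevrey $\sigma$ hypoelliptic at any point of the circle.
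\end{thm}

\begin{proof}
Choose $k>\sigma-1$. Take $N$ and $\widetilde\varphi$ as in the previous proof, before the rescaling, and let
\[
D:=\big\{(z,w):\ e^{\widetilde\varphi(z)}\big(|w|^2+|z|^{2N+4}\big)<1\big\}.
\]
This domain is bounded because $\widetilde\varphi\geq0$. Near $\partial D$, the defining function $\widetilde\varphi+\log(|w|^2+|z|^{2N+4})$ is real-analytic and has positive radial derivative. Both summands are plurisubharmonic. Where $z\neq0$, the complex Hessian of the first is positive on vectors with non-zero $z$-component, and that of the second is positive on $\partial_w$. Where $z=0$, the vector $\partial_{z_1}$ lies in the kernel of the Levi form. This proves (i).

We have $D=D_\psi$, where
\[
\psi:=\widetilde\varphi-\log\big(1-|z|^{2N+4}e^{\widetilde\varphi}\big)\qquad\text{on}\quad X:=\{|z|^{2N+4}e^{\widetilde\varphi}<1\}.
\]
Since $-\log(1-e^y)$ is convex and increasing for $y<0$, $\psi$ is a Reinhardt weight. Moreover $\psi-\widetilde\varphi=O(|z|^{2N+4})$. So (ii) follows from Theorems \ref{zero-thm} and \ref{obs-thm} and Proposition \ref{drift-prop}.

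For (iii), let $V$ be a closed ball centered at $q$ that does not contain $p$. Let $\mathcal E$ be the Fr\'echet space of smooth functions on $\C^{n+1}$ supported in $V\cap\overline D$, and let $B$ be the Bergman projection of $D$. For $f\in\mathcal E$, the canonical solution with datum $g=\dbar f$ is $f-Bf$, which equals $-Bf$ near $p$.

Suppose all these solutions were of Gevrey class $\sigma$ near $p$. Then the closed, convex, balanced sets
\[
\mathcal E_j:=\big\{f\in\mathcal E:\ |\partial^\beta Bf(Z)|\leq j^{|\beta|+1}\beta!^{\,\sigma}\ \text{ for all }\beta\text{ and all }Z\in D,\ |Z-p|<1/j\big\}
\]
would cover $\mathcal E$. By Baire's theorem, one of them would contain a set of the form $\{f\in\mathcal E:\|f\|_{C^M}\leq c\}$.

Following Kerzman \cite{kerzman}, take $Z'\in D$ near $q$ and let $f$ be a radial bump function of integral $1$, centered at $Z'$, with radius $\frac12\dist(Z',\partial D)$. Then $Bf$ is the Bergman kernel with second argument $Z'$, and $\|f\|_{C^M}\leq C\dist(Z',\partial D)^{-C}$. The kernel would thus be $\sigma$-regular at $(p,q)$, contradicting (ii).

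The last assertion follows because the canonical solution is $\dbar^*\mathcal Ng$, where $\mathcal N$ is the $\dbar$-Neumann operator.
\end{proof}

These singularities are not visible in the $C^\infty$ category, since the $\dbar$-Neumann problem is subelliptic on every bounded pseudoconvex domain with real-analytic boundary \cite{kohn, diederich-fornaess}.

\section{Pointwise estimates and analyticity\\ when the coefficients are positive}\label{monomial-sec}

\subsection{Statement of the result}

\begin{thm}\label{monomial-thm}
Let $\varphi$ be a weight of the form \eqref{monomial}.
\begin{enumerate}
\item[\emph{(i)}] On each compact subset of $\{z\neq z'\}$ there are $C,c>0$ such that
\[
|K_{\tau\varphi}(z,z')|\leq Ce^{\tau\varphi(z)+\tau\varphi(z')}e^{-c\tau}\qquad\forall\tau\geq1.
\]
\item[\emph{(ii)}] The Szeg\H{o} and Bergman kernels of $\Omega_\varphi$ continue analytically across every pair of distinct points of $M_\varphi$.
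\end{enumerate}
\end{thm}

\subsection{The moments at complex arguments}
Here $\phi(x)=\sum_\gamma A_\gamma e^{\gamma\cdot x}$. For $\Re a_j>0$ and $\Re\lambda>0$, put
\[
G(a,\lambda):=\int_{\R^n}e^{a\cdot x-\lambda\phi(x)}\,dx.
\]
The formula $c_\alpha(\lambda)=\pi^nG(\alpha+\mathbf 1,\lambda)$ extends the moments to complex $\alpha$.

\begin{lem}\label{saddle-lem}
There are $\theta,C>0$, depending only on $\Gamma$, with the following property. Let $a\in[1,\infty)^n$, $\Lambda>0$ and $\gamma_0\in\Gamma$. Let $x^0$ minimize $\Lambda\phi(x)-a\cdot x$, and put $\omega_\gamma:=\Lambda A_\gamma e^{\gamma\cdot x^0}$. Then
\[
g(\xi,\eta):=\frac{G\big(a+\eta\,\omega_{\gamma_0}\gamma_0,\ (1+\xi)\Lambda\big)}{G(a,\Lambda)}
\]
has no zeros for complex $|\xi|,|\eta|\leq2\theta$. For real $|\xi|,|\eta|\leq\theta$,
\[
|g(i\xi,i\eta)|\geq e^{-C|a|(\xi^2+\eta^2)}.
\]
\end{lem}

\begin{proof}
Note that $a=\sum\omega_\gamma\gamma$. We follow the critical point by solving
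\[
(1+t\xi)\Lambda\nabla\phi(x)=a+t\eta\,\omega_{\gamma_0}\gamma_0\qquad(0\leq t\leq1)
\]
for $x=x(t)\in\C^n$, with $x(0)=x^0$. Put $\omega'_\gamma:=(1+t\xi)\Lambda A_\gamma e^{\gamma\cdot x}$. Differentiating in $t$ gives
\[
\sum_\gamma\omega'_\gamma\,(\gamma\cdot\dot x-h_\gamma)\,\gamma=0,\qquad h_\gamma:=-\frac{\xi}{1+t\xi}+\delta_{\gamma\gamma_0}\,\eta\,\frac{\omega_\gamma}{\omega'_\gamma}.
\]
These are the normal equations of a weighted least squares problem. Cramer's rule and the Cauchy--Binet formula give Jacobi's expression for the solution:
\[
\dot x=\frac{\sum_Ep_E\,v_E}{\sum_Ep_E},\qquad p_E:=(\det E)^2\prod_{\gamma\in E}\omega'_\gamma .
\]
Here $E$ runs over the bases of $\R^n$ contained in $\Gamma$, and $v_E$ solves $\gamma\cdot v_E=h_\gamma$ for $\gamma\in E$.

As long as $|x-x^0|$ is less than a small constant, all the $p_E$ have argument in $[-\pi/3,\pi/3]$, and hence $|\dot x|\leq C\theta$. For small $\theta$ the solution therefore exists up to $t=1$. At that time $|x-x^0|\leq C\theta$ and $\omega'_\gamma=(1+O(\theta))\omega_\gamma$.

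Write $a':=a+\eta\,\omega_{\gamma_0}\gamma_0$, and shift the contour from $\R^n$ to $x+\R^n$. This is allowed because $\Im x$ and $\xi$ are small, so the integrand decays uniformly during the shift. We obtain $G(a',(1+\xi)\Lambda)=e^{a'\cdot x-\sum\omega'_\gamma}I$, where
\[
I:=\int_{\R^n}\exp\Big(-\sum_\gamma\omega'_\gamma\,(e^{\gamma\cdot y}-1-\gamma\cdot y)\Big)dy .
\]
Let $U(y):=\sum\omega_\gamma(e^{\gamma\cdot y}-1-\gamma\cdot y)$ and $I_0:=\int e^{-U}$. Each summand of $U$ is non-negative, so the exponent in $I$ is $-(1+O(\theta))U$. By convexity, $U(y)/4\geq U(y/4)$. Hence
\[
|I-I_0|\leq C\theta\int Ue^{-U/2}\leq C\theta\int e^{-U/4}\leq C4^n\theta I_0\leq I_0/2
\]
for small $\theta$, and $g$ has no zeros.

Since $\sum\omega_\gamma\leq|a|$, the same formulas show that the pluriharmonic function $\log|g\,e^{-(a'-a)\cdot x^0}|$ is $O(|a|)$ for $|\xi|,|\eta|\leq2\theta$. It vanishes at the origin and is invariant under complex conjugation. Its restriction to imaginary arguments is therefore even, and so is $O(|a|(|\xi|^2+|\eta|^2))$ on the smaller polydisc. For imaginary $\eta$ the exponential factor has modulus $1$, and the lower bound follows.
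\end{proof}

\subsection{Proof of Theorem \ref{monomial-thm}}
Write $\varphi(z)=P(u)$, and let $\lambda\geq1$. Integrating over the cube $u+[0,1/\lambda]^n$ gives
\begin{equation}\label{term}
\frac{u^\alpha}{c_\alpha(\lambda)}\leq C\lambda^ne^{\lambda P(u)}
\end{equation}
for all real $\alpha\in[0,\infty)^n$, uniformly for $u$ in a bounded set. Using \eqref{term} at $2u$, we find $C_1$ such that
\begin{equation}\label{tail}
\frac{u^\alpha}{c_\alpha(\lambda)}\leq C\,2^{-|\alpha|/2}e^{-\lambda}\qquad(|\alpha|\geq C_1\lambda).
\end{equation}

(i) Put $\lambda=2\tau$ and $u_j=|\zeta_j|=|z_jz_j'|$. It suffices to work near a fixed pair with $z\neq z'$, and with $\lambda$ large. By the inequality of arithmetic and geometric means, $2P(u)\leq\varphi(z)+\varphi(z')$. Since $\Gamma$ contains pure powers, the inequality is strict unless $|z_j|=|z_j'|$ for all $j$. When it is strict, \eqref{term} and \eqref{tail} already give (i).

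Otherwise, for some $j$ we have $\zeta_j=u_je^{i\beta}$ with $u_j>0$ and $0<\beta<2\pi$. This persists, with uniform bounds, at nearby pairs. We must show that $\sum\zeta^\alpha/c_\alpha(\lambda)=O(e^{\lambda(P(u)-c)})$, and we call quantities of this size negligible. Halving $u_j$ lowers $P$ by a fixed amount. So \eqref{term}, used at the new point, shows that $u^\alpha/c_\alpha(\lambda)$ is negligible for $\alpha_j\leq2\eps\lambda$, if $\eps$ is small. By \eqref{tail}, the terms with $|\alpha|\geq C_1\lambda$ have a negligible sum.

Fix the other components of $\alpha$, each at most $C_1\lambda$, and let $f(\xi)$ be $u^\alpha/c_\alpha(\lambda)$ with $\alpha_j=\xi$. For $\eps\lambda\leq\xi\leq2C_1\lambda$, apply Lemma \ref{saddle-lem} with $a=\alpha+\mathbf 1$, $\Lambda=\lambda$, and $\gamma_0$ a multiple of the $j$-th coordinate vector. The bounds $\omega_\gamma\leq|a|\leq C\lambda$ for the pure powers show that the coordinates of $x^0$ are bounded above. Then $\eps\lambda\leq a_j\leq C\lambda e^{x^0_j}$ shows that $x_j^0$ is bounded below. So $\omega_{\gamma_0}$ is comparable to $\lambda$. Thus $f$ is holomorphic within distance $c\lambda$ of this interval, and
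\[
|f(\xi+i\eta)|\leq f(\xi)\,e^{C\eta^2/\lambda}\qquad(|\eta|\leq c\lambda).
\]

Let $\mathcal R$ be a rectangle with horizontal sides at heights $\pm\eps'\lambda$, whose vertical sides pass through half-integers in $[\eps\lambda,2\eps\lambda]$ and $[C_1\lambda,2C_1\lambda]$. The residue theorem gives
\[
\sum_{m\in\N\cap\mathcal R}f(m)e^{im\beta}=\int_{\partial\mathcal R}f(\xi)\,\frac{e^{i\beta\xi}}{e^{2\pi i\xi}-1}\,d\xi .
\]
The fraction is $O(e^{-c|\Im\xi|})$ on $\partial\mathcal R$. For small $\eps'$, the integrand is therefore at most $Cf(\Re\xi)e^{-c|\Im\xi|/2}$. This is negligible on the vertical sides by the bounds above, and on the horizontal sides by \eqref{term}. Summing over the $O(\lambda^{n-1})$ choices of the other components proves (i).

(ii) If $z\neq z'$, part (i) makes the integral \eqref{szego} and its Bergman analogue converge in a full neighborhood of the pair. Small values of $\lambda$ cause no difficulty, because $1/c_\alpha(\lambda)$ is increasing.

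It remains to continue $F$ across $(\zeta,s)=(u,P(u)+it)$, where $u_j=|z_j|^2$ and $t\neq0$. By conjugation we may assume $t>0$. Put $\Lambda_*:=\max\{1,|\alpha|/(2C_1)\}$. By Lemma \ref{saddle-lem}, we can deform the path in \eqref{F-def} to
\[
\lambda=\Lambda-i\eps(\Lambda-\Lambda_*)_+\qquad(\Lambda>0).
\]
Indeed, on this path and between it and the real axis, $|c_\alpha(\lambda)|^{-1}\leq c_\alpha(\Lambda)^{-1}e^{C\eps|\Im\lambda|}$. So for small $\eps$, and $\Im s$ near $t$,
\[
\Big|\frac{\zeta^\alpha e^{-\lambda s}}{c_\alpha(\lambda)}\Big|\leq\frac{|\zeta^\alpha|}{c_\alpha(\Lambda)}\,e^{-\Lambda\Re s-t|\Im\lambda|/2}.
\]
If $\Lambda\geq2\Lambda_*$, then $|\Im\lambda|\geq\eps\Lambda/2$ on the path, and there are $O(\Lambda^n)$ such indices $\alpha$. By \eqref{term}, their total contribution is $O(e^{-c\Lambda})$ for $(\zeta,s)$ in a small neighborhood of the given point. In the remaining range, either $\Lambda\leq2$ or $|\alpha|\geq C_1\Lambda$. The first case gives a bounded sum, and the second is covered by \eqref{tail}. Hence the series of deformed integrals converges absolutely and uniformly in that neighborhood, and gives the continuation. \qed

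\end{document}
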